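\documentclass[11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rng}{rng}
\DeclareMathOperator{\St}{St}
\newcommand{\N}{\mathbb N}
\newcommand{\X}{\mathfrak X}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\Li}{\mathscr L_\infty}
\newcommand{\e}{\varepsilon}

\title[Prescribed saturation]{Banach spaces with the scalar-plus-compact property and prescribed saturation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every Banach space $X$ with a shrinking basis and no copy of $c_0$ we construct a predual of $\ell_1$ which contains $X$, is saturated with subspaces of $X$, and has the scalar-plus-compact property. We also construct an $\ell_1$-saturated $\Li$-space with this property. This determines which spaces can saturate a separable $\Li$-space with the scalar-plus-compact property, and which spaces embed into a predual of $\ell_1$ with this property.
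\end{abstract}
\maketitle

\section{Introduction}
The method of J.~Bourgain and F.~Delbaen \cite{BD} produces $\Li$-spaces as closed unions of uniform copies of spaces $\ell_\infty(\Gamma_q)$ inside $\ell_\infty(\Gamma)$. It gave the first such spaces without $c_0$, and it can yield $\ell_p$-saturated ones \cite{H,GPZ}. S.A.~Argyros and R.~Haydon \cite{AH} combined it with the coding of \cite{GM} and obtained a hereditarily indecomposable space with the \emph{scalar-plus-compact property}: each bounded operator on it is $\lambda Id+K$ with $K$ compact.

Spaces with this property may contain classical spaces. Every separable reflexive space of Szlenk index $\omega$ embeds into one \cite{AFH}, and an example containing $\ell_1$ is announced in \cite{AR}. These results prescribe a single subspace. A.~Manoussakis, A.~Pelczar-Barwacz and M.~\'Swi\c{e}tek \cite{MPS} obtained control of all subspaces. Their space has the scalar-plus-compact property, has dual isomorphic to $\ell_1$, and is saturated with unconditional basic sequences. The isomorphic type of these sequences is not prescribed.

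We show that it can be prescribed, and that unconditionality is not needed. Spaces are real and infinite dimensional, and subspaces are closed and infinite dimensional. A space is \emph{$X$-saturated} if each of its subspaces contains an isomorphic copy of a subspace of $X$.

\begin{theorem}\label{A}
Let $X$ have a shrinking basis and contain no copy of $c_0$. There is a Bourgain--Delbaen $\Li$-space $\X$ such that
\begin{enumerate}
\item $\X$ has the scalar-plus-compact property,
\item $\X$ contains a copy of $X$ and is $X$-saturated,
\item $\X^*$ is isomorphic to $\ell_1$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{B}
There is an $\ell_1$-saturated Bourgain--Delbaen $\Li$-space with the scalar-plus-compact property.
\end{theorem}

Thus there are $\ell_p$-saturated spaces with the scalar-plus-compact property for all $1\le p<\infty$. The case $X=\ell_2$ already implies the theorem of \cite{MPS}. The two theorems are optimal in the following sense.

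\begin{corollary}\label{C}
Let $X$ be a Banach space.
\begin{enumerate}
\item[(a)] There is an $X$-saturated separable $\Li$-space with the scalar-plus-compact property if and only if $X$ contains $\ell_1$, or $X$ has a subspace with separable dual and no copy of $c_0$. Its dual can be taken isomorphic to $\ell_1$ if and only if the second alternative holds.
\item[(b)] If $X$ has an unconditional basis, there is an $X$-saturated separable space with the scalar-plus-compact property if and only if $X$ is not $c_0$-saturated.
\item[(c)] $X$ embeds into a space with the scalar-plus-compact property and dual isomorphic to $\ell_1$ if and only if $X^*$ is separable and $X$ contains no copy of $c_0$.
\end{enumerate}
\end{corollary}
\begin{proof}
By Sobczyk's theorem a separable space with the scalar-plus-compact property does not contain $c_0$. A separable $\Li$-space not containing $\ell_1$ has dual isomorphic to $\ell_1$ \cite{LS,Ha}. This gives necessity in all three parts. For sufficiency in (a), recall that a space with separable dual contains a shrinking basic sequence. For (b), apply James' theorem that a space with an unconditional basis and no copy of $c_0$ is reflexive or contains $\ell_1$; see \cite{LT} for both facts. In (c), $X$ embeds by \cite[Theorem B]{FOS} into a space with no copy of $c_0$ and with dual isomorphic to $\ell_1$. That space has a shrinking basis \cite{JRZ}, so Theorem \ref{A} applies to it.
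\end{proof}

Part (c) covers all separable reflexive spaces, and so removes the restriction on the Szlenk index in \cite{AFH}. For spaces with separable dual it answers the question, stated in \cite{AR}, whether every separable space without $c_0$ embeds into a separable indecomposable space. We do not settle that question for nonseparable duals.

We use the framework of \cite{AH}, including rapidly increasing sequences and the splitting of local supports, with projections on arbitrary intervals as in \cite{MPS}. A copy of $X$ is placed along each branch of a coding tree, by a variant of the $c$-decompositions of \cite{FOS}; compare the tree constructions of \cite{AF,AR}. The mixed Tsirelson operations are applied only to functionals which almost vanish on all these copies. This is a form of saturation under constraints \cite{OS,AM}, related also to the augmentations of \cite{FOS}. Dependent sequences then draw a given subspace towards one branch. Finally, operators with values near a branch must be excluded. For this we arrange that every noncompact operator on $\X$ preserves $c_0$-trees whose order exceeds the Bourgain index \cite{B} of $c_0$ in $X$.

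Section 2 describes the general construction and Section 3 defines $\X$. Sections 4, 5 and 6 treat rapidly increasing, dependent and passive sequences. Operators are studied in Section 7 and saturation in Section 8. Theorem \ref{B} is proved in Section 9.

\section{The base BD-$\Li$ construction}

\subsection{Families of finite sets}
A family of finite subsets of $\N$ is \emph{regular} if it contains the singletons, is compact in $2^\N$, and is closed under subsets and spreads (moving elements to the right). By K\"onig's lemma, a family whose closure contains no infinite set lies in a regular family.

Let $\G$ be regular and $\e>0$. A finitely supported probability $c$ on $\N$ is \emph{$(\G,\e)$-flat} if $c(G)\le\e$ for all $G\in\G$. If such a $c$ is carried by $\{q_1,q_2,\dots\}$, where $q_0<q_1<\cdots$, then
\begin{equation}\label{flat}
\sum\{c(q_k): H\cap(q_{k-1},q_k]\neq\emptyset\}\le\e\qquad(H\in\G).
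\end{equation}
The coordinate functions are weakly null in $C(\G)$, so by Mazur's theorem every infinite set carries a flat probability. Hence there is a regular family $\G[\e]\supset\G$ containing all sets $F\cup\{a,b\}$ with $F$ finite and carrying no flat probability. In particular every infinite set contains a member of $\G[\e]$ which carries one.

For regular $\F$ let $\F^{(0)}$ consist of the sets with at most one element. A finite set $H$ belongs to $\F^{(l+1)}$ if there is $F\in\F$ such that, for each maximal interval $J$ of $\N\setminus F$, the set $H\cap J$ is the union of a member of $\F^{(l)}$ and at most two points. These families are hereditary and increasing, and $\F\subset\F^{(1)}$. By induction and compactness of $\F$, their closures contain no infinite set.

Put $m_j=2^{4^j}$ for $j\ge1$. We shall fix a regular family $\F_0$ containing all sets $F$ with $\#F\le\max\{2,\min F\}$. Choose recursively a regular $\G_j\supset\F_{j-1}^{(m_j)}$ and let $\F_j=\G_j[m_j^{-3}]$. We say \emph{$j$-flat} for $(\G_j,m_j^{-3})$-flat.

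\subsection{Definition}
We construct finite sets $\Delta_q$ of \emph{nodes of rank $q$}, and put $\Gamma_q=\bigcup_{p\le q}\Delta_p$ and $\Gamma=\bigcup_q\Gamma_q$. Along with them we define a triangular basis $(d^*_\gamma)$ of the span of the unit vectors $e^*_\gamma\in\ell_1(\Gamma)$. For an interval $I$, let $P_I^*$ be the coordinate projection onto the span of the $d^*_\gamma$ with rank in $I$, and let $P^*_q=P^*_{[1,q]}$.

An \emph{atom} is a pair $(\eta,I)$ of a node and an interval. We identify $\eta$ with $(\eta,\N)$. A \emph{scheme} is a formal finite combination $b=\sum_s\mu_s(\eta_s,I_s)$ of distinct atoms. Its \emph{mass} is $|b|=\sum|\mu_s|$, and it acts as the functional $\sum\mu_sP^*_{I_s}e^*_{\eta_s}$. We restrict $b$ to an interval by intersecting all $I_s$ with that interval. The scheme \emph{lives in} $(p,q)$ if $I_s\subset(p,q)$ and $\rank\eta_s<q$ for all $s$. It \emph{fits} $(p,q)$ if moreover all $q!\mu_s$ are integers.

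Each node $\gamma$ has a \emph{type} in $\{0,1,\dots\}$ and at most one \emph{predecessor} $\gamma^-$, of the same type and smaller rank. It has a \emph{start} $p(\gamma)<\rank\gamma$, equal to $\rank\gamma^-$ when $\gamma^-$ exists. It also has an \emph{increment} $b_\gamma$, a scheme of mass at most $1/16$ living in $(p(\gamma),\rank\gamma)$. We set
\[
d^*_\gamma=e^*_\gamma-e^*_{\gamma^-}-b_\gamma .
\]
Here and below, terms involving nonexistent nodes are zero. The \emph{chain} of $\gamma$ consists of $\gamma$ and its iterated predecessors. We write $\xi\preceq\gamma$ for its members, $R(\gamma)$ for the set of their ranks, and $\gamma|q$ for the last member of rank at most $q$.

Nodes of type $0$ are specified in Sections 3 and 9, as are the \emph{$p$-admissible} schemes. Call the types $6,10,14,\dots$ \emph{protected}. In both settings the $p$-admissible schemes have mass at most $1$, and form an absolutely convex set which is closed under restrictions and decreases with $p$. This set contains every atom whose node has an unprotected type greater than $p$.

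During the recursion we choose an injection $\rho:\Gamma\to\N$ with $\rho(\xi)>\rank\xi$. For $1\le j<q$ the nodes of type $j$ and rank $q$ are the tuples $(q,j,\xi,b)$ described as follows. Either $\xi$ is a node of type $j$ and rank $p<q$, or $\xi$ is absent and $p=j$. We require $R(\xi)\cup\{q\}\in\F_j$, and
\begin{itemize}
\item if $j$ is even, $b$ is a $p$-admissible scheme fitting $(p,q)$;
\item if $j$ is odd, $b=0$ when $\xi$ is absent, and otherwise $b=(\eta,(p,q))$ with $\eta\in\Gamma_{q-1}$ of type $4\rho(\xi)$.
\end{itemize}
The predecessor is $\xi$, the start is $p$ and the increment is $b/m_j$.

We shall often use the following consequence. Suppose that $b_k$ is $q_{k-1}$-admissible and fits $(q_{k-1},q_k)$ for each $k$. If $j$ is even and $\emptyset\ne F\subset\{q_k:q_{k-1}\ge j\}$ belongs to $\F_j$, then some chain of type $j$ has set of ranks $F$ and increments $b_k/m_j$, $q_k\in F$.

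\subsection{The analysis of nodes}
If $\xi$ is the first node of rank greater than $q$ in the chain of $\gamma$, then
\begin{equation}\label{eval}
e^*_\gamma=\sum_{\zeta\preceq\gamma}(d^*_\zeta+b_\zeta),\qquad P_q^*e^*_\gamma=e^*_{\gamma|q}+P^*_qb_\xi .
\end{equation}
Induction on $\rank\gamma$ gives $\|P^*_qe^*_\gamma\|_1\le1+4/16\le2$. So the adjoints $i_q:\ell_\infty(\Gamma_q)\to\ell_\infty(\Gamma)$ of the $P_q^*$ are compatible extension operators of norm at most $2$. The closed union $\X$ of their ranges is an $\Li$-space. It is spanned by the vectors $d_\gamma$ biorthogonal to $(d^*_\gamma)$, and has a finite dimensional decomposition (FDD) with projections $P_qx=i_q(x|_{\Gamma_q})$. The norm of $\X^*$ is $2$-equivalent on $\ell_1(\Gamma)$ to the $\ell_1$-norm. Also $\|d^*_\gamma\|\le3$ and $|b(x)|\le4|b|\,\|x\|$.

Ranges, finite supports and block sequences refer to this FDD. We write $x>p$ if $P_px=0$. For $j\ge1$ let $\|x\|_j$ be the supremum of $|x(\gamma)|$ over the nodes of type $j$. By \eqref{eval},
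\begin{equation}\label{local}
\|i_qu\|_j\le4\|i_qu\|/m_j\quad\text{if $u$ vanishes on the nodes of type $j$.}
\end{equation}
More generally, let $x=\sum_ki_{q_k}u_k$ be a finite sum, with $u_k$ supported by $\Gamma_{q_k}\setminus\Gamma_{q_{k-1}}$. Then
\begin{equation}\label{sum}
x(\gamma)=\sum_ku_k(\gamma|q_k)+\sum_\xi b_\xi(P_{q(\xi)}x).
\end{equation}
Here $\xi\preceq\gamma$ runs over the nodes for which $[p(\xi),\rank\xi)$ contains some $q_k$, and $q(\xi)$ is the last such $q_k$.

The next notion measures how much of a scheme is of type $j\ge1$. For $s\in\N$ define $\Lambda_j(b,s)\in\ell_1(\Gamma)$, linearly in the scheme $b$, by $\Lambda_j((\eta,I),s)=1_I(s)\Lambda_j(\eta,s)$ and
\[
\Lambda_j(\eta,s)=\begin{cases}
\sum_{\xi\preceq\eta}\Lambda_j(b_\xi,s)&\text{if $\eta$ has type less than $j$,}\\
e^*_\eta&\text{if $\eta$ has type $j$,}\\
0&\text{if $\eta$ has type greater than $j$.}
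\end{cases}
\]
Put $\kappa_j(b)=\sup_s\|\Lambda_j(b,s)\|_1$. In the first line at most one summand is nonzero. Hence $\kappa_j(b)\le|b|$, and $\kappa_j(\eta)\le\max_{\xi\preceq\eta}\kappa_j(b_\xi)$ when $\eta$ is not of type $j$. In particular
\begin{equation}\label{content}
\kappa_j(\eta)\le1/m_i\quad\text{if $\eta$ has type $i\ge1$, $i\ne j$.}
\end{equation}

For $\gamma$ of positive type, its \emph{$p$-tail} is the atom $\gamma^{[p]}=(\gamma,[\rank\xi,\infty))$, where $\xi\preceq\gamma$ is the first node of rank greater than $p$. Thus $x(\gamma)=b_\xi(x)+\gamma^{[p]}(x)$ for $x>p$.

\section{The space $\X$}
Until Section 9, $X$ is as in Theorem \ref{A}. We renorm it so that its shrinking basis $(f_i)$ is normalized and bimonotone. There are two kinds of nodes of type $0$: averaging nodes and words.

\subsection{Averaging nodes}
For $C\in\N$ consider the tree of finite sequences $(x_k)$ of rational combinations of $(f_i)$ with $\|x_k\|\ge1/C$ and $\|\sum\pm x_k\|\le C$ for all signs. It is countable, and it is well founded by the Bessaga--Pe\l czy\'nski theorem. Fix a regular family $\A_0$ whose order, as a tree, exceeds the orders of all these trees. A Schreier family of large countable order will do. Let $\A_i=\A_{i-1}[2^{-i}]$.

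A sequence $(v_k)$ is \emph{$\A$-bounded} if there is $C$ such that, for each $i$, we have $\|\sum_{k\in G}\pm v_k\|\le C$ for all signs and all $G\in\A_i$ with $\min G$ large enough. This property passes to subsequences. By the choice of $\A_0$ and a small perturbation, \emph{no seminormalized sequence in $X$ is $\A$-bounded}.

An \emph{averaging node with label $i\ge1$} and rank $q$ is given by a predecessor, which is an averaging node with label $i$ and rank $p<q$ (or is absent, and then $p=i<q$), and by an increment fitting $(p,q)$. We admit exactly those $\gamma$ for which
\begin{equation}\label{avg}
R(\gamma)\in\A_i,\qquad\sum_{\xi\preceq\gamma}|b_\xi|\le\frac1{16},\qquad
\sum_{\xi\preceq\gamma,\ \rank\xi\in G}|b_\xi|\le2^{-i}\quad(G\in\A_{i-1}).
\end{equation}
For every $p$, the $p$-tail of such a node is the scheme $\gamma^{[p]}=\gamma-\sum_{\xi\preceq\gamma}b_\xi$. It acts as $\sum_{\xi\preceq\gamma}d^*_\xi$.

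\subsection{Words}
The tree $\T$ consists of the sequences $t=((\eta_1,r_1),\dots,(\eta_n,r_n))$, $n\ge0$, in which $\eta_i$ is a node of type $\sigma(t_{i-1})$ and rank less than $r_i$. Here $t_i$ is the initial segment of length $i$, $r_0=0$ and $\rank t=r_n$. The map $\sigma$ is an injection of $\T$ into the protected types with $\sigma(t)>\rank t$, chosen during the recursion. Thus $e^*_{\eta_i}$ is supported by the ranks in $(r_{i-1},r_i)$. A \emph{branch} is an infinite sequence $\beta$ with all $\beta_n\in\T$. We write $t|q$ for the longest initial segment of rank at most $q$. The set $\overline\T$ of all members and branches of $\T$ is compact, where $t^n\to\beta$ means that $t^n|q=\beta|q$ eventually, for each $q$.

Let $\theta=1/48$. A \emph{word} is a pair $w=(t,a)$ with $t\in\T$ of length $n\ge1$, $a=(a_i)_{i\le n}$, $a_i\in2^{-i-2}\mathbb Z$ and $\|\sum a_if_i^*\|\le1$. Its rank is $\rank t$. Its initial segments $w_i$ are again words. We define the \emph{level} $\ell(w)$ recursively. Let $o_l$ be the largest $i\in[1,n)$ with $\ell(w_i)<l$, or $0$ if there is none. Then $\ell(w)$ is the largest $l\in[0,n]$ with
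\[
\Big\|\sum_{o_l<i\le n}a_if_i^*\Big\|\le\theta^l,
\]
and we put $o(w)=o_{\ell(w)}$. Let $\lambda_i=\theta^{1-\ell(w)}a_i$ for $o(w)<i\le n$, and $\lambda_i=0$ otherwise. Note that $|\lambda_i|\le\theta$.

For $o(w)<i\le n$, iterating $h\mapsto o(w_h)$ from $h=i$ leads to $o(w)$. The words $w_h$ met before $o(w)$ form the \emph{stack} $\St(w,i)$. For $i\le o(w)$ the stack is empty. Its members have distinct levels, all at least $\ell(w)$, and each is the last word of its level among $w_1,\dots,w_i$.

The predecessor of $w$ is the member of $\St(w,n-1)$ of level $\ell(w)$. If there is none, $p(w)=0$. The increment is
\[
b_w=\sum_{v\in\St(w,n-1),\ v\ne w^-}\theta^{\ell(v)-\ell(w)}\big(v,(p(w),r_n)\big)+\lambda_n\big(\eta_n,(r_{n-1},r_n)\big).
\]
Its mass is at most $3\theta=1/16$. Induction on $n$ gives, for $r_{i-1}\le q<r_i$,
\begin{align}
e^*_w&=\sum_{o(w)<h\le n}\big(\theta^{\ell(w_h)-\ell(w)}d^*_{w_h}+\lambda_he^*_{\eta_h}\big),\qquad
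\Lambda_j(w,s)=\sum_h\lambda_h1_{(r_{h-1},r_h)}(s)\Lambda_j(\eta_h,s),\label{word}\\
P_q^*e^*_w&=\sum_{v\in\St(w,i-1)}\theta^{\ell(v)-\ell(w)}e^*_v+\lambda_iP^*_qe^*_{\eta_i}.\label{stack}
\end{align}
If $h$ is least with $r_h>p$, we call $t_h$ the \emph{$p$-root} of $w$ and put $w^{[p]}=(w,[r_h,\infty))$. If $\rank w\le p$ the tail is zero. Thus $x(w)=\lambda_hx(\eta_h)+w^{[p]}(x)$ for $x>p$.

If $w_i$ and $w_{i'}$ are consecutive in the chain of $w$, the maximality of $\ell(w_{i'})$ gives $\|\sum_{i<h\le i'}a_hf^*_h\|>\theta^{\ell(w)+1}$. So the lengths occurring in a chain form a set $\{i_1<\dots<i_k\}$ such that some element of $B_{X^*}$ has norm at least $\theta$ on each $(i_s,i_{s+1}]$. As $(f_i)$ is shrinking, such sets have no infinite limit. The ranks in a chain are a spread of the lengths. The sets $F\in\A_i$ with $\min F>i$, $i\in\N$, have no infinite limit either. We can therefore fix $\F_0$, before constructing any nodes, so that
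\begin{equation}\label{zero}
R(\gamma)\in\F_0\quad\text{for all $\gamma$ of type $0$.}
\end{equation}

\subsection{Admissible schemes}
For $t\in\T$ of length $n\geq1$ and a scheme $b$ let
\[
z_t=\sum_{w=(t,a)}\theta^{-\ell(w)}a_nd_w,\qquad
\tau_t(b)=\Big\|\sum_{i\le n}b(z_{t_i})f^*_i\Big\|,\qquad\tau(b)=\sup_t\tau_t(b),
\]
and $\nu(b)=\max\{\tau(b),\sup_{j\text{ protected}}\kappa_j(b)\}$. These seminorms do not increase under restrictions. For $b$ living in $(p,q)$ they depend only on $\Gamma_{q-1}$, so the following definition completes the recursion.

\begin{definition}
An atom $(\eta,I)$ is \emph{$p$-high} if $\eta$ has type greater than $p$, or $\eta$ is an averaging node with label greater than $p$, or $\eta$ is a word and $p\le r_h<\min I$ for one of its ranks $r_h$. A scheme is $p$-high if all its atoms are. It is \emph{$p$-admissible} if it is $p$-high, $|b|\le1$ and $\nu(b)\le2^{-p}$.
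\end{definition}

Summing over increments and inducting on the rank, we see that a node $\gamma$ of type $i\ge1$ has $\tau(\gamma)\le2^{-i}$, and $\kappa_j(\gamma)\le2^{-i}$ for protected $j\neq i$. So admissibility has the properties announced in Section 2. By \eqref{avg} and \eqref{word}, $\tau(\gamma)\le2$ for every node. The same formulas give the next lemma; in (d) one uses that the $\eta_i$ with $i>h$ have distinct types greater than $p$.

\begin{lemma}\label{tails}
Let $g=\gamma^{[p]}$ and let $j$ be protected. Then $|g|\le2$, $\|g\|\le4$, and the following hold.
\begin{enumerate}
\item[(a)] If $x>p$, then $|x(\gamma)-g(x)|\le\|x\|/4$. Hence $\|x\|\le\frac43\sup_\gamma|\gamma^{[p]}(x)|$.
\item[(b)] If $\gamma$ is an averaging node, then $\nu(g)=0$.
\item[(c)] If $\gamma$ has type $i\ge1$, then $\tau(g)\le2^{-p}$, and $\kappa_j(g)\le2^{-p}$ unless $j=i$.
\item[(d)] If $\gamma=w=(t,a)$ has $p$-root $t_h$, then $\kappa_j(g)\le2^{-p}$ unless $j=\sigma(t_i)$ for some $i\ge h$. Moreover $g$ acts as a combination of the $d^*_{w_i}$, $i\ge h$, plus a scheme $g'$ with $\tau(g')\le2^{-p}$. Thus $\tau_{t'}(g)\le2^{-p}$ unless $t'$ extends $t_h$.
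\end{enumerate}
\end{lemma}

For a branch $\beta$ let $J_\beta f_i=z_{\beta_i}$. Let $\|x\|_\beta$ be the supremum of $|x(w)|$ over the words $w=(\beta_n,a)$, $n\in\N$.

\begin{lemma}\label{branch}
$\frac14\|x\|\le\|J_\beta x\|_\beta\le\|J_\beta x\|\le2\|x\|$ for $x\in X$. In particular $X$ embeds into $\X$.
\end{lemma}
\begin{proof}
The upper bound is the inequality $\tau(\gamma)\le2$. Let $x=\sum_{i\le n}x_if_i$. Rounding $3/4$ times a norming functional gives a word $w=(\beta_n,a)$ with $\sum a_ix_i\ge\|x\|/2$. Let $h$ run over the positive terms of the orbit of $n$ under $h\mapsto o(w_h)$. By \eqref{word}, $\sum a_ix_i=\sum_h\theta^{\ell(w_h)}(J_\beta x)(w_h)\le2\|J_\beta x\|_\beta$. Branches exist because there are nodes of every even type.
\end{proof}

\section{Rapidly Increasing Sequences}
The following lemma replaces the basic inequality of \cite{AH}.

\begin{lemma}\label{basic}
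Let $\|x_k\|\le1$ and $s_k\in\rng x_k\subset(q_{k-1},q_k]$. Let $c$ be a $j$-flat probability on $\{q_k\}_{k\ge1}$ and $c_k=c(q_k)$. Put either $D_k(b)=b(x_k)$ for all $k$, or $D_k(b)=b(x_k)-\Lambda_j(b,s_k)(x_k)$ for all $k$. Suppose that each node $\gamma$ satisfies one of the conditions
\begin{enumerate}
\item[(i)] $\gamma$ has type less than $j$ and $R(\gamma)\in\F_{j-1}$;
\item[(ii)] there is a scheme $b$ with $|b|\le1/16$ and $|D_k(\gamma-b)|\le\e$ for all but at most two $k$.
\end{enumerate}
Then $\sum_kc_k|D_k(b)|\le(2\e+20m_j^{-3})|b|$ for every scheme $b$.
\end{lemma}
\begin{proof}
On atoms $|D_k|\le5$. For a set $K$ of indices let $c_K=\sum_{k\in K}c_k$, and let $K\wedge H$ be the set of $k\in K$ with $\rng x_k\cap H\ne\emptyset$. We claim that for all $l$, $\gamma$ and finite $K$ there is $H\in\F_{j-1}^{(l)}$ with
\[
\sum_{k\in K}c_k|D_k(\gamma)|\le(2\e+5\cdot2^{-l})c_K+5c_{K\wedge H}.
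\]
This is clear for $l=0$. For the inductive step let $F=R(\gamma)$ in case (i). In case (ii) let $F$ consist of the points $s_k$ for the exceptional $k$. For a maximal interval $J$ of $\N\setminus F$ let $K_J=\{k\in K:\rng x_k\subset J\}$. In both cases there is a scheme $b_J$ of mass at most $1/16$ with $|D_k(\gamma-b_J)|\le\e$ on $K_J$; in case (i) it is an increment or zero. So for some atom $(\eta_J,I_J)$,
\[
\sum_{k\in K_J}c_k|D_k(\gamma)|\le\e c_{K_J}+\frac1{16}\sum_{k\in K_J}c_k|D_k(\eta_J,I_J)|.
\]
Apply the inductive hypothesis to $\eta_J$ and $\{k\in K_J:\rng x_k\subset I_J\}$, obtaining $H_J$. For any other $k\in K_J$, either $D_k(\eta_J,I_J)=0$ or $\rng x_k$ meets the set $\partial I_J$ of endpoints of $I_J$. Summing over the $J$ with $K_J\ne\emptyset$ proves the claim for $l+1$, with $H=F\cup\bigcup_J(J\cap(H_J\cup\partial I_J))$.

Taking $l=m_j$ and using \eqref{flat} gives the bound $2\e+10m_j^{-3}$ for nodes. The two endpoints of an atom add at most $10m_j^{-3}$.
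\end{proof}

\begin{definition}
A bounded block sequence $(x_k)$ is a \emph{RIS} if $\sup_{j\ge1}m_j\limsup_k\|x_k\|_j<\infty$. A finitely supported vector $y$ is \emph{$(C,j)$-exact} if
\[
|b(y)|\le C\big(\kappa_j(b)+|b|m_j^{-2}\big)\quad\text{for every scheme }b.
\]
In that case $\|y\|\le2C$. A sequence $(b_k)$ of schemes with rational coefficients is \emph{free} if their intervals are finite and tend to infinity and, for each $p$, $b_k$ is eventually $p$-admissible. A bounded block sequence $(x_k)$ is \emph{active} if $b_k(x_k)\not\to0$ for some free $(b_k)$, and \emph{passive} otherwise.
\end{definition}

\begin{lemma}\label{exact}
Every RIS $(x_k)$ is weakly null. Let moreover $(b_k)$ be free, let $T$ be an operator on $\X$, and suppose that $b_k(x_k)\to\mu$ and $b_k(Tx_k)\to\mu'$. Then there is $C$ with the following property. For all even $j$, all $p$ and all $\e>0$ there are a $(C,j)$-exact $y>p$ in the span of $(x_k)$, a finitely supported $y'>p$ and a node $\eta$ of type $j$ such that
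\[
|y(\eta)-\mu|<\e,\qquad|y'(\eta)-\mu'|<\e,\qquad\|Ty-y'\|<\e.
\]
\end{lemma}
\begin{proof}
Assume $\|x_k\|\le1$. By \eqref{local}, $\|x_k\|_i\le4/m_i$ for $i\ge\max\rng x_k$. After passing to a subsequence there is therefore $C_0$ such that, for each $i$, $\|x_k\|_i\le C_0/m_i$ for all but at most one $k$. Fix $j$, discard the exceptional $k$ for $i=j$, and let $c$ be as in Lemma \ref{basic}. Use the second form of $D_k$. Nodes of type less than $j$ satisfy (i), by \eqref{zero}. The others satisfy (ii) with $b=0$ and $\e=C_0m_j^{-3}$. Since $|\Lambda_j(b,s_k)(x_k)|\le C_0\kappa_j(b)/m_j$, the vector $y=m_j\sum c_kx_k$ is $(2C_0+20,j)$-exact. So every subsequence has convex combinations of arbitrarily small norm, and $(x_k)$ is weakly null.

Pass to a further subsequence and choose $(q_k)$ as follows: $\rng x_k\subset(q_{k-1},q_k)$, the scheme $b_k$ is $q_{k-1}$-admissible and fits $(q_{k-1},q_k)$, and $x'_k=P_{(q_{k-1},q_k)}Tx_k$ satisfies $\|Tx_k-x_k'\|\to0$. Take a $j$-flat $c$ carried by a set $F\in\F_j$ far out in $\{q_k\}$. Let $y=m_j\sum c_kx_k$ and $y'=m_j\sum c_kx'_k$, and let $\eta$ end the chain with ranks $F$ and increments $b_k/m_j$. Then $y(\eta)=\sum c_kb_k(x_k)$ and $y'(\eta)=\sum c_kb_k(Tx_k)$.
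\end{proof}

The next argument is that of \cite[Section 5]{AH}.

\begin{lemma}\label{split}
Let $S_k$ be uniformly bounded operators from $\X$ to a Banach space. If $S_kx_k\to0$ for every RIS, then $S_kx_k\to0$ for every bounded block sequence. Consequently the FDD is shrinking and $\X^*$ is isomorphic to $\ell_1(\Gamma)$.
\end{lemma}
\begin{proof}
Write $x_k=i_{q_k}u_k$ with $q_k=\max\rng x_k$. Obtain $x^J_k$ by restricting $u_k$ to the nodes of type at most $J$. By \eqref{local}, $(x^J_k)_k$ is a RIS for each $J$. Hence $S_kx_k^{J_k}\to0$ if $J_k\to\infty$ slowly enough. By \eqref{local} again, $(x_k-x_k^{J_k})$ is a RIS. For the last assertion take all $S_k$ equal to one functional.
\end{proof}

We shall also need a version of James' blocking argument.

\begin{lemma}\label{james}
Let $(x_k)$ be active. For all large odd $j$ and all $p$ there are $p\le s_0<s_1<\cdots$, vectors $v_i$ in the span of $(x_k)$ with $\|v_i\|\le1$ and $\rng v_i\subset(s_{i-1},s_i]$, and a $j$-flat probability $c$ on $\{s_i\}_{i\ge1}$, such that $v=\sum c(s_i)v_i$ has norm at least $1/4$. Moreover $\|v\|_l\le5/m_l$ for $1\le l<j$.
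\end{lemma}
\begin{proof}
We may assume that $\|x_k\|\le1$ and $b_k(x_k)\ge\delta>0$, with $b_k$ and $q_k$ as in the proof of Lemma \ref{exact}. Let $\alpha_l$ be the limit, as $r\to\infty$, of the infimum of $\|\sum c(q_k)x_k\|$ over probabilities on $\{q_k:q_k>r\}$ with support in $\F_j^{(l)}$. Then $\alpha_0\le1$. With $m=m_{j+1}$, chains of type $j+1$ show that $\alpha_m\ge\delta/m>2^{-m}$. So $\alpha_{l+1}>\alpha_l/2>0$ for some $l<m$.

Choose successive such combinations of norm at most $2\alpha_l$, with supports $G_i\in\F_j^{(l)}$ far out. Divide them by $2\alpha_l$ to get $v_i$, and let $s_i=\max G_i$. Take a $j$-flat $c$ carried by a member of $\F_j$. The union of the corresponding $G_i$ lies in $\F_j^{(l+1)}$, so $\|v\|\ge1/4$. The last assertion follows from \eqref{flat}: a node acts as an increment, or as zero, on each $v_i$ whose range misses the ranks of its chain.
\end{proof}

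\section{Dependent sequences}
Chains of odd type control operators, and branches of $\T$ produce copies of subspaces of $X$.

\begin{proposition}\label{rigid}
For every operator $T$ on $\X$ there is $\lambda$ such that $b_k(Tx_k-\lambda x_k)\to0$ for every RIS $(x_k)$ and every free $(b_k)$.
\end{proposition}
\begin{proof}
We first show that $b_k(x_k)\to0$ implies $b_k(Tx_k)\to0$. Otherwise we may assume that $b_k(Tx_k)\to2\delta>0$. Fix a large odd $j$, and a node $\xi_0$ of type $j$ and rank $q_0>j$ without predecessor. Given $\xi_{n-1}$ of rank $q_{n-1}$, let $j_n=4\rho(\xi_{n-1})$. Lemma \ref{exact} gives a $(C,j_n)$-exact $y_n>q_{n-1}$, a vector $y'_n>q_{n-1}$ and a node $\eta_n$ of type $j_n$ with
\[
|y_n(\eta_n)|\le m_j^{-3},\qquad y'_n(\eta_n)\ge\delta,\qquad\|Ty_n-y_n'\|\le m_j^{-3}.
\]
Take $q_n$ beyond both ranges and $\rank\eta_n$, and let $\xi_n=(q_n,j,\xi_{n-1},(\eta_n,(q_{n-1},q_n)))$. Stop at the first $N$ for which $\{q_1,\dots,q_N\}$ carries a $j$-flat probability $c$. All $\xi_n$ are nodes, by the definition of $\F_j$. For $y=\sum c(q_n)y_n$ we have $(Ty)(\xi_N)\ge\delta/m_j-m_j^{-3}$.

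We estimate $\|y\|$ by Lemma \ref{basic}, applied to $(y_n/2C)$ with the first form of $D_n$ and $\e=O(m_j^{-3})$. Nodes of type less than $j$ satisfy (i). A node of type $i>j$ satisfies (ii) with $b=0$, by exactness and \eqref{content}, since $j_n=i$ for at most one $n$.

Let $\gamma$ have type $j$. If $\xi_{n-1}$ is not in its chain, then no increment of the chain involves a node of type $j_n$, because $\rho$ is injective. Increments with start at least $q_0$ involve only types greater than $q_0$. So if the chain contains no $\xi_h$, then $\kappa_{j_n}(\gamma^{[q_0]})\le1/m_{q_0}$ for all $n$. Then (ii) holds, with $b$ the increment of the first node of rank greater than $q_0$. Otherwise let $\xi_h$ be the last common node. For $n\le h$ we have $y_n(\gamma)=y_n(\eta_n)/m_j$, and for $n\ge h+2$ we have $\kappa_{j_n}(\gamma)\le1/m_{q_0}$. So (ii) holds with $b=0$. Hence $\|y\|=O(m_j^{-3})$ with a constant independent of $j$, a contradiction.

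Now take nodes $\zeta_k$ of odd types tending to infinity and of increasing ranks. Then $v_k=d_{\zeta_k}$ is a RIS by \eqref{local}, the sequence $g_k=(\zeta_k,\{\rank\zeta_k\})$ is free, and $g_k(v_k)=1$. We may assume that $g_k(Tv_k)\to\lambda$. Suppose that $b_k(x_k)\to\mu$ and $b_k(Tx_k)\to\mu'$. RIS are weakly null and free sequences are weak$^*$ null. So we can interlace subsequences in such a way that $(x_k+v_k)$ is a RIS and all cross terms tend to zero. For rationals $\mu_k\to\mu$, a fixed positive multiple of $(b_k-\mu_kg_k)$ is free, and $(b_k-\mu_kg_k)(x_k+v_k)\to0$. The first part gives $\mu'=\lambda\mu$, and the proposition follows.
\end{proof}

\begin{proposition}\label{active}
If a block subspace $Y$ contains an active RIS, then it contains a copy of a subspace of $X$.
\end{proposition}
\begin{proof}
As $X$ does not contain $c_0$, it has a normalized block sequence $h_k=\sum_{n\in G_k}\alpha_nf_n$ with $|\alpha_n|\le2^{-k}$ on $G_k$. Here the $G_k$ are successive intervals and $\min G_1\geq2$. By Lemma \ref{exact} and rescaling we construct a branch $\beta=((\eta_n,r_n))_n$ and $(C,j_n)$-exact vectors $y_n\in Y$, where $j_n=\sigma(\beta_{n-1})$, such that
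\[
\rng y_n\subset(r_{n-1},r_n),\qquad y_n(\eta_n)=1,\qquad r_{\min G_k-1}\ge\#G_k.
\]
Let $v_n=y_n-\theta z_{\beta_n}$. Fix $k$, put $p=r_{\min G_k-1}$, and let $g$ be a $p$-tail. We claim that $|g(v_n)|\le(3C+1)2^{-p}$ for all but at most two $n\in G_k$.

For tails of averaging nodes and of nodes of positive type this follows from exactness and Lemma \ref{tails}(b),(c). Let $g=w^{[p]}$ with $w=(t,a)$. If $t$ does not extend $\beta_{n-1}$, the estimate follows from Lemma \ref{tails}(d). If $t$ extends $\beta_n$ and $n>\min G_k$, then $g(y_n)=\lambda_n=\theta g(z_{\beta_n})$ by \eqref{word}, so $g(v_n)=0$. At most two values of $n$ remain.

The claim and Lemma \ref{tails}(a) give
\[
\Big\|\sum_{n\in G_k}\alpha_ny_n-\theta J_\beta h_k\Big\|=O(2^{-k}).
\]
By Lemma \ref{branch} and the principle of small perturbations, $Y$ contains a sequence equivalent to a tail of $(h_k)$.
\end{proof}

\section{Passive sequences}
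Let $(v_n)$ be passive. For each $\e>0$ there is $p$ such that, for all large $n$,
\begin{equation}\label{passive}
|b(v_n)|\le\e\max\{|b|,2^p\nu(b)\}\quad\text{for all $p$-high schemes }b.
\end{equation}
Indeed, otherwise we restrict the offending schemes to the ranges of the $v_n$, rescale them and approximate their coefficients by rationals. This gives a free sequence showing that $(v_n)$ is active.

\begin{lemma}\label{close}
If $(v_n)$ is passive and $\beta$ is a branch, then $\inf_{x\in X}\|v_n-J_\beta x\|_\beta\to0$.
\end{lemma}
\begin{proof}
Take $\e$ and $p$ as in \eqref{passive}. For large $n$ we have $\rng v_n\subset(r_h,r_l]$, where $r_l>r_h\ge p$ are ranks of $\beta$. Let $W$ be the finite set of words $(\beta_i,a)$ with $i\le l$. Let $b$ be a combination of members of $W$ with $|b|\le1$ and $b(z_{\beta_i})=0$ for $i\le l$. When $b$ is expanded by \eqref{word}, the total coefficient of $\eta_i$ is $\theta b(z_{\beta_i})=0$. Hence $\nu(b)=0$. Delete the words of rank at most $r_h$ and restrict to $(r_h,r_l]$. The resulting scheme is $p$-high, still has $\nu=0$, and has the same value at $v_n$. So $|b(v_n)|\le\e$.

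By duality there is $x$ in the span of $f_1,\dots,f_l$ with $|v_n-J_\beta x|\le\e$ on $W$. By \eqref{stack} with $q=r_l$, $\|v_n-J_\beta x\|_\beta\le2\e$.
\end{proof}

For $v\ne0$ write $p(v)=\min\rng v-1$.

\begin{lemma}\label{trim}
Let $v$ be finitely supported, with $\|v\|=1$ and $|v(\gamma)|\ge9/10$. Let $L$ be a finite set of branches with $\|v\|_\beta\le1/10$ for $\beta\in L$. Then $|\gamma^{[p]}(v)|\ge1/2$ for some $p\ge p(v)$. If $\gamma$ is not a word we can take $p=p(v)$. If $\gamma$ is a word, we can arrange that its $p$-root has rank in $\rng v$ and lies on no branch from $L$.
\end{lemma}
\begin{proof}
If $\gamma$ is not a word, use Lemma \ref{tails}(a). If $\gamma=(t,a)$, let $p$ be the maximum of $p(v)$ and the ranks of the initial segments which $t$ shares with members of $L$. Then $|(P_pv)(\gamma)|\le2/10$ by \eqref{stack}. By \eqref{word}, $(v-P_pv)(\gamma)$ differs from $\gamma^{[p]}(v)$ by at most $3\theta$. So $|\gamma^{[p]}(v)|\ge1/2$, and in particular the root has rank in $\rng v$.
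\end{proof}

\begin{proposition}\label{sums}
Let $(v_k)$ be seminormalized, passive and $\A$-bounded. There is $\delta>0$ such that for all $i\ge1$ and $k_0$ there are $G\in\A_i$ with $\min G\ge k_0$ and an $(i-1)$-admissible atom $g$ with $g(\sum_{k\in G}v_k)\ge\delta$.
\end{proposition}
\begin{proof}
We have $\|v_k\|_\beta\to0$ for each branch $\beta$. Otherwise Lemmas \ref{close} and \ref{branch} would give a seminormalized $\A$-bounded sequence in $X$.

Choose $\gamma_k$ with $|v_k(\gamma_k)|\ge\frac9{10}\|v_k\|$. On an infinite set $M$, either no $\gamma_k$ is a word, or $\gamma_k=(t^k,a^k)$ and $t^k\to\beta\in\overline\T$. Apply Lemma \ref{trim}, with $L=\{\beta\}$ if $\beta$ is a branch and $L=\emptyset$ in the other cases. In the case of words, the ranks of the resulting roots tend to infinity, and eventually these roots are not initial segments of $\beta$. After thinning $M$ they are pairwise incomparable. Let $g_k$ be the resulting tail, restricted to $\rng v_k$ and given a suitable sign. By Lemma \ref{tails}, for some $\delta_0>0$,
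\[
|g_k|\le2,\qquad g_k(v_k)\ge\delta_0,\qquad\sum_{k\in M}\tau_t(g_k)\le4\quad(t\in\T).
\]

Thin $M$ so that $\min M>i+k_0+2$ and there are integers $q_k$ with the following properties. The range of $v_k$ lies in $(q',q_k)$ and $2^{-k-5}g_k$ fits $(q',q_k)$, where $q'$ is the preceding one of these integers (initially $q'=i$). Moreover $q_k$ is at most the successor of $k$ in $M$. Choose $G'\subset M$ such that $\{q_k:k\in G'\}$ belongs to $\A_i$ and carries an $(\A_{i-1},2^{-i})$-flat $c$. Round $c(q_k)$ down to a multiple $c_k$ of $2^{-k}$.

There is an averaging node $g$ with label $i$, ranks $q_k$ and increments $c_kg_k/32$, $k\in G'$. Since $c_k\le2^{-i}$, we have $\nu(g)\le2^{-i}$. The set $G=G'\setminus\{\min G'\}$ is a spread of a subset of $\{q_k:k\in G'\}$, so $G\in\A_i$. Finally $\sum_{k\in G}c_k\ge1/4$, so $g(\sum_Gv_k)\ge\delta_0/128$.
\end{proof}

\section{Bounded operators on the space $\X$}
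We begin with a disjointification argument of Dieudonn\'e--Grothendieck type. Consider a forest $N$ with an integer rank which strictly increases along the order and has finite level sets. Write $v|q$ for the last element of rank at most $q$ which precedes or equals $v$.

\begin{lemma}\label{disjoint}
Let $\mu_k$ be uniformly bounded positive measures on finite sets $E_k\subset N$, whose ranks tend to infinity and are at most $q_k$. Suppose that $N$ has no infinite branch, or that we may increase the $q_k$. For each $\e>0$, after passing to a subsequence, there are $B_k\subset E_k$ with $\mu_k(E_k\setminus B_k)<\e$ such that each $v\in N$ satisfies $v|q_k\in B_k$ for at most one $k$.
\end{lemma}
\begin{proof}
Let $\overline N$ be the compact space of all initial paths in $N$, whether empty, finite or infinite. We may assume that the $E_k$ are disjoint and that $\mu_k\to\mu$ weak$^*$ on $\overline N$. The sets $U_k=\{v\in\overline N:v|q_k\in E_k\}$ are clopen. If there is no infinite branch, each point lies in finitely many of them, so $\mu(U_k)\to0$. In the other case we get the same conclusion by increasing $q_k$, since $U_k$ then decreases to $E_k$ and $\mu(E_k)\to0$. Pass to a subsequence with $(q_k)$ increasing and $\mu_l(U_k)<\e2^{-k}$ for $l>k$. Put $B_l=E_l\setminus\bigcup_{k<l}U_k$.
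\end{proof}

For $x$ as in \eqref{sum} and a word $w$, formula \eqref{stack} gives
\begin{equation}\label{wsum}
x(w)=\sum_k\sum_{v\in\St(w,h_k)}\theta^{\ell(v)-\ell(w)}u_k(v)+\sum_i\lambda_i(P_{q(i)}x)(\eta_i).
\end{equation}
Here $h_k$ is the largest index with $r_{h_k}\le q_k$. The last sum is over those $i$ for which $[r_{i-1},r_i)$ contains some $q_k$, and $q(i)$ is the last such $q_k$.

\begin{proposition}\label{V}
Let $S$ be a noncompact operator on $\X$. There is a bounded block sequence $(x_k)$ with $\inf\|Sx_k\|>0$ and the following property. Given $i$ and $\e>0$, for every $G\in\A_i$ with $\min G$ large enough and all signs, there is $x$ with $\|x\|\le12$ and $\|Sx-\sum_{k\in G}\pm Sx_k\|\le\e$.
\end{proposition}
\begin{proof}
For $j\ge1$ let $\omega_j(p)$ be the supremum of $\|Si_qu\|$ over all $q>p$ and all $u$ of norm at most $1$ supported by nodes of type $j$ in $\Gamma_q\setminus\Gamma_p$.

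\textbf{Case 1.} $\omega_j(p)\not\to0$ for some $j$. Then there are $\delta>0$, functionals $\phi_k\in B_{\X^*}$ and sets $E_k\subset\Gamma_{q_k}\setminus\Gamma_{q_{k-1}}$ of nodes of type $j$ such that $\psi_k=P^*_{q_k}S^*\phi_k$ satisfies $|\psi_k|(E_k)\ge2\delta$. The nodes of type $j$, ordered by $\preceq$, have no infinite branch. Apply Lemma \ref{disjoint} to the restrictions of $|\psi_k|$ to $E_k$. Let $u_k$ be the sign of $\psi_k$ on $B_k$ and zero elsewhere, and let $x_k=i_{q_k}u_k$. Then $\|Sx_k\|\ge\delta$.

Let $G\in\A_i$ and $x=\sum_{k\in G}\pm x_k$, with $x>p\ge\max\{i,j,6\}$. We show that $\|x\|\le2$. Let $H_s$ be the supremum of $|g(x)|$ over $s$-high atoms $g$. We claim that
\begin{equation}\label{high}
H_s\le8\cdot2^{-s}\|x\|\qquad(s\ge p).
\end{equation}
Since $H_s=0$ for large $s$, we use backward induction. Formulas \eqref{sum} and \eqref{wsum} apply to each $P_qx$, after truncating the $u_k$ and lowering the last relevant $q_k$ to $q$ if necessary. Their first sums vanish except at nodes of type $j$.

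If $\eta$ has type $l>s$, its increments $b_\xi$ are $p(\xi)$-high, with distinct starts $p(\xi)\ge l$. Hence
\begin{equation}\label{high2}
|(P_qx)(\eta)|\le\frac1{16}\sum_{s'\ge l}H_{s'}\le2^{-l}\|x\|\quad\text{for all }q.
\end{equation}
If $\eta$ is an averaging node with label $l>s$, the ranks of the nodes $\xi$ in \eqref{sum} form a spread of a subset of $G\in\A_{l-1}$. So $|(P_qx)(\eta)|\le4\cdot2^{-l}\|x\|$ by \eqref{avg}. For atoms these two bounds at most double. Finally, an $s$-high atom of a word $w$ gives $(P_{q'}x)(w)-(P_qx)(w)$ with $q,q'\ge r_h\ge s$. In \eqref{wsum} the terms involving $\eta_1,\dots,\eta_h$ cancel. The remaining nodes have distinct types greater than $s$, so by \eqref{high2} they contribute at most $2\theta2^{-s}\|x\|$. This proves \eqref{high}.

Now let $\gamma$ be any node. If it has positive type, the first sum in \eqref{sum} has at most one nonzero term, and at most one increment with start below $p$ contributes. Thus
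\[
|x(\gamma)|\le1+\|x\|/4+\sum_{s\ge p}H_s\le1+\|x\|/2.
\]
For an averaging node, \eqref{sum} and \eqref{avg} give $|x(\gamma)|\le\|x\|/4$. For a word, at most one node of type at most $p$ contributes to \eqref{wsum}, so $|x(\gamma)|\le3\theta\|x\|$. Hence $\|x\|\le2$.

\textbf{Case 2.} $\omega_j(p)\to0$ for all $j\ge1$. As $S^*$ is not compact, there are $\phi_k\in B_{\X^*}$ such that the $\ell_1$-norm of $\psi_k=S^*\phi_k$ outside $\Gamma_k$ stays away from zero. The part of this norm carried by any fixed positive type tends to zero. After passing to a subsequence we find finite sets $E_k$, with ranks tending to infinity and $|\psi_k|(E_k)\ge3\delta>0$, of one of the following kinds.
\begin{enumerate}
\item[(a)] All $E_k$ consist of averaging nodes.
\item[(b)] All $E_k$ consist of words.
\item[(c)] All $E_k$ consist of nodes of positive type, and no type occurs in two of them.
\end{enumerate}
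Choose $q_k$ with $E_k\subset\Gamma_{q_k}$ and $|\psi_k|(\Gamma\setminus\Gamma_{q_k})\le\delta/2$; these may be increased. We apply Lemma \ref{disjoint}. In case (a) we use the order $\preceq$. In case (b) we let a word precede its extensions of the same level. In case (c) we use $\T$, and transport the measures by sending a node of type $\sigma(t)$ to $t$; nodes whose type is outside the range of $\sigma$ are all retained. Let $u_k$ be the sign of $\psi_k$ on the retained part of $E_k$, and let $x_k=i_{q_k}u_k$. Then $\|Sx_k\|\ge\delta$. As $\omega_j\le2\|S\|$, we may also assume that $x_k>q_{k-1}$ and $\sum_j\omega_j(q_k)/m_j\le2^{-k}$.

Fix any finite $G$ and signs. Relabel the corresponding terms as $u_1,\dots,u_n$ and $q_1,\dots,q_n$, absorbing the signs. We define $x=\sum_{h\le n}i_{q_h}(u_h-u'_h)$ recursively, with $u_1'=0$. For $h>1$ and $\gamma\in\Gamma_{q_h}\setminus\Gamma_{q_{h-1}}$ of positive type let
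\[
u'_h(\gamma)=b_\xi(P_{q_{h-1}}x),
\]
where $\xi\preceq\gamma$ is the first node of rank greater than $q_{h-1}$. Elsewhere $u'_h=0$. These corrections cancel the increments in \eqref{eval}. Thus $x(\gamma)=\sum_hu_h(\gamma|q_h)$ for $\gamma\in\Gamma_{q_n}$ of positive type, and so $|x(\gamma)|\le1$. For averaging nodes, \eqref{sum} gives $|x(\gamma)|\le1+\|x\|/4$.

Let $w=(t,a)$ be a word. In the double sum in \eqref{wsum} each level contributes at most once, by the disjointification in case (b). So this sum has modulus at most $2$. By \eqref{eval}, $(P_{q(i)}x)(\eta_i)$ differs from $x(\eta_i|q(i))$ by at most $4\|x\|/m_{\sigma(t_{i-1})}$, and these errors sum to at most $\|x\|$. If $x(\eta_i|q(i))\ne0$, we are in case (c), and the type of $\eta_i$ occurs in some $u_h$ with $q_h\le q(i)$. Then $t|q_h=t_{i-1}$. By the disjointification this happens for at most one $i$. Hence $|x(w)|\le2+\theta(1+\|x\|)$.

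Altogether $\|x\|\le2\max_{\Gamma_{q_n}}|x|\le2(3+\|x\|/4)$, so $\|x\|\le12$. On nodes of type $j$ we have $|u'_h|\le48/m_j$. Therefore
\[
\Big\|Sx-\sum_{k\in G}\pm Sx_k\Big\|\le\sum_h\|Si_{q_h}u_h'\|\le48\sum_{k\in G}2^{-k}.\qedhere
\]
\end{proof}

\begin{theorem}\label{spc}
The space $\X$ has the scalar-plus-compact property.
\end{theorem}
\begin{proof}
Given $T$, let $S=T-\lambda Id$ with $\lambda$ from Proposition \ref{rigid}. By Lemma \ref{split}, $b_k(Sx_k)\to0$ for all free $(b_k)$ and all bounded block sequences $(x_k)$. Since $(S^*b_k)$ is weak$^*$ null, a gliding hump gives
\begin{equation}\label{free}
\|S^*b_k\|\to0\quad\text{for every free }(b_k).
\end{equation}
Suppose that $S$ is not compact and take $(x_k)$ from Proposition \ref{V}. It is weakly null, so after passing to a subsequence there is a seminormalized block sequence $(v_k)$ with $\sum\|Sx_k-v_k\|<\infty$. This sequence is $\A$-bounded, and it is passive by \eqref{free}. For each $i$, Propositions \ref{sums} and \ref{V} give an $(i-1)$-admissible atom $g_i$, which we restrict to the range of the sum on which it acts, and a vector $x$ with $\|x\|\le12$ and $g_i(Sx)\ge\delta/2$. This contradicts \eqref{free}.
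\end{proof}

\section{Saturation of the space $\X$}
By Proposition \ref{active} it remains to treat a block subspace $Y$ which contains no active RIS. We fix such a $Y$.

Let $Q_j(v)$ be the supremum of the numbers $|d^*_\gamma(v)|$, $\gamma\in\Gamma$, and of the numbers $|\gamma^{[p(v)]}(v)|$, where $\gamma$ is an averaging node or has type in $[1,j]$. A normalized block sequence $(v_n)$ is \emph{quiet} if $Q_j(v_n)\to0$ for each $j$. Then $\|v_n\|_j\le4/m_j+Q_j(v_n)$. So a quiet sequence in $Y$ is a RIS, and hence is passive.

\begin{lemma}\label{quiet}
Every block subspace $Y'$ of $Y$ contains a quiet sequence.
\end{lemma}
\begin{proof}
Given $j$ and $\e>0$, we need vectors $v\in Y'$, arbitrarily far out, with $Q_j(v)<\e\|v\|$.

\textbf{Case 1.} $Y'$ contains an active sequence. Let $\delta(J,p)$ be the supremum of $|b(x)|$ over $p$-admissible $b$ and finitely supported $x\in B_Y$ with $x>p$ and $\|x\|_l\le5/m_l$ for $1\le l<J$. As $Y$ has no active RIS, $\delta(J,p)\to0$ when $J,p\to\infty$. Take $v=\sum c(s_i)v_i>p$ from Lemma \ref{james}, for a large odd $J>j$. By \eqref{flat}, the $d^*_\gamma$ and the tails of averaging nodes have modulus at most $4m_J^{-3}$ at $v$.

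Let $g=\gamma^{[p(v)]}$ with $\gamma$ of type in $[1,j]$. The indices $i$ for which $(s_{i-1},s_i]$ meets $R(\gamma)$ have total weight at most $m_J^{-3}$. Split the other indices into maximal intervals $K$. On each of them $g$ acts as zero or as a single $p$-admissible increment. Call $K$ good if $c$ conditioned on $K$ is $(\F_{J-1},1/m_J)$-flat. By \eqref{flat} the corresponding average of the $v_i$ is among the vectors defining $\delta(J,p)$. For every other $K$ of positive weight, a subset of $\{s_i:i\in K\}$ from $\F_{J-1}$ has more than the fraction $1/m_J$ of that weight. The union of these subsets lies in $\F_{J-1}^{(2)}$, so these $K$ have total weight at most $m_J^{-2}$. Thus $|g(v)|\le8m_J^{-2}+\delta(J,p)$, which suffices since $\|v\|\ge1/4$.

\textbf{Case 2.} All bounded block sequences in $Y'$ are passive. Then $Y'$ does not contain $c_0$, since Proposition \ref{sums} would turn a block $c_0$-basis into an active sequence of sums. Choose $q_0<q_1<\cdots$ and normalized $x_k\in Y'$ with range in $(q_{k-1},q_k]$, such that $|b(x)|\le2^{-k}\|x\|$ whenever $b$ is $q_{k-1}$-admissible and $q_{k-1}<x\in Y'$.

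For any tail $g$ of a node $\gamma$ of type in $[1,j]$, define $\hat g$ on the span of $(x_k)$ by $\hat g(x_k)=g(x_k)$ if $(q_{k-1},q_k]$ meets $R(\gamma)$, and $\hat g(x_k)=0$ otherwise. On a maximal interval of indices of the second kind beginning at $k>1$, $g$ acts as zero or as a $q_{k-2}$-admissible increment, so its norm there is at most $2^{1-k}$. Hence the $\hat g$ are uniformly bounded. Moreover $|g(x)-\hat g(x)|\le2^{3-k_0}\|x\|$ if $x$ is in the span of $(x_k)_{k\ge k_0}$ and $g=\gamma^{[p(x)]}$. For $g=d^*_\gamma$ and for tails of averaging nodes put $\hat g=g$.

Suppose that $Q_j(x)\ge\e\|x\|$ on the span of a tail of $(x_k)$. Then $\sup_g|\hat g(x)|$ is an equivalent norm on a further tail. This remains so, far enough out, after rounding each $\hat g(x_k)$ towards zero to a multiple of $2^{-k}$. The sets $\{q_k:\hat g(x_k)\ne0\}$ lie in $\F_j$, so the rounded functionals have a countable weak$^*$ closure $K$. Thus a subspace of $Y'$ embeds into $C(K)$. But $C(K)$ is $c_0$-saturated for countable compact $K$ \cite{PS}, a contradiction.
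\end{proof}

\begin{lemma}\label{localize}
Let $(v_n)\subset Y$ be quiet and $\e>0$. There are $p^*$ and sets $C_n\subset\N$, $B_n\subset\T$ of bounded cardinality, with the elements of $C_n$ and the ranks in $B_n$ tending to infinity, such that for large $n$ and $p^*\le p\le p(v_n)$ the following holds. If $|\gamma^{[p]}(v_n)|>2\e$, then either $\gamma$ has type in $C_n$, or $\gamma=(t,a)$ is a word and $t$ extends a member of $B_n$.
\end{lemma}
\begin{proof}
Take $p^*$ from \eqref{passive} for $\e/8$. Let $M=2^{p^*}$ and $p_n=p(v_n)$. Among the nodes $\gamma$ with $|\gamma^{[p_n]}(v_n)|>\e$, let $C_n$ be the set of positive types which occur, and $A_n$ the set of $p_n$-roots of the words. By quietness no averaging node occurs for large $n$, and the elements of $C_n$ tend to infinity.

If $\#C_n\ge M$, average $M$ suitably signed tails of distinct types. If $\#A_n\ge M$, do the same with tails having distinct, hence incomparable, roots. In the latter case first delete the least rank from each interval; by quietness this changes the values at $v_n$ by $o(1)$. In both cases, for large $n$, we obtain a $p^*$-high scheme $b$ with $|b|\le1$ and $b(v_n)>\e/2$. By Lemma \ref{tails}, $\nu(b)\le2/M+2^{-p_n}\le3/M$. This contradicts \eqref{passive}. So $C_n$ and $B_n=A_n\cup\sigma^{-1}(C_n)$ have bounded cardinality, and the ranks in $B_n$ tend to infinity.

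For $\gamma$ of positive type, $\gamma^{[p]}(v_n)-\gamma^{[p_n]}(v_n)$ is zero or the value of a $p^*$-admissible increment, so its modulus is at most $\e/8$. For a word $(t,a)$ the difference is zero or $\lambda_hv_n(\eta_h)$, with $\eta_h$ of type greater than $p^*$. All increments of $\eta_h$ are $p^*$-admissible, so in the same way $|v_n(\eta_h)|\le2\e$ unless $t_{h-1}\in\sigma^{-1}(C_n)$. The conclusion follows.
\end{proof}

\begin{theorem}\label{sat}
The space $\X$ is $X$-saturated.
\end{theorem}
\begin{proof}
Every subspace contains a copy of a block subspace, so it suffices to consider $Y$ as above. Suppose that some $\|\cdot\|_\beta$ is an equivalent norm on a block subspace of $Y$. Take a quiet sequence in that subspace. By Lemmas \ref{close} and \ref{branch}, and small perturbations with respect to $\|\cdot\|_\beta$, a subsequence spans a copy of a subspace of $X$.

Suppose now that there is no such $\beta$. By Lemma \ref{quiet}, for each finite set of branches $Y$ then contains a quiet sequence which tends to zero in all the corresponding seminorms. We shall construct an active RIS in $Y$, which is a contradiction.

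Fix $N\ge10$ and $\e=1/(Nm_N)$. We choose quiet sequences $(v^k_n)_n$ in the order $k=N,N-1,\dots,1$, and apply Lemma \ref{localize} to each. After passing to a subsequence, the sets $B^k_n$ accumulate only at a finite set $L^k\subset\overline\T$. We require that $\|v^i_n\|_\beta\to0$ for all branches $\beta\in L^k$ with $k>i$.

Take $p\ge N$ larger than all the numbers $p^*$ and the ranks of the finite members of all $L^k$. Choose successive vectors $v_1,\dots,v_N$, with $v_k$ a term of $(v^k_n)_n$, and denote the associated sets by $C^k$ and $B^k$. Taking each $v_k$ far enough, we ensure the conclusion of Lemma \ref{localize} and the following.
\begin{enumerate}
\item[(1)] $v_1$ lies after $p$, and after the first rank exceeding $p$ on each branch in $\bigcup_kL^k$.
\item[(2)] The sets $C^k$ are pairwise disjoint and lie above $N$, and $|d^*_\gamma(v_k)|\le1/4$ for all $\gamma$.
\item[(3)] $\|v_i\|_\beta\le\e$ for all branches $\beta\in L^k$ with $k>i$.
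\item[(4)] For $k>1$ there is $s_k\ge\max\rng v_{k-1}$ such that each branch in $L^k$ has a rank in $[\max\rng v_{k-1},s_k]$. Each $t\in B^k$ has rank greater than $s_k$ and satisfies $t|s_k=\beta|s_k$ for some $\beta\in L^k$.
\end{enumerate}

Each $p$-tail has modulus at most $2\e$ on all but at most one $v_k$. For nodes other than words this follows from (2). For a word $w=(t,a)$, let $k$ be the largest index, if any, such that $t$ extends a member of $B^k$, and take $\beta$ from (4). Only the indices $i<k$ need attention. If $\beta$ is finite, the $p$-root of $w$ has rank greater than $s_k$, so $w^{[p]}(v_i)=0$. If $\beta$ is a branch, then (1), \eqref{stack} and (3) give $|w^{[p]}(v_i)|=|v_i(w)|\le2\|v_i\|_\beta\le2\e$. Consequently $v=\sum_kv_k$ satisfies
\begin{equation}\label{ris}
\|v\|\le\tfrac43(4+2N\e)\le8,\qquad\|v\|_l\le32/m_l+2N\e\le34/m_l\quad(1\le l\le N).
\end{equation}

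Apply Lemma \ref{trim} to $v_i$ and the branches in $\bigcup_{k>i}L^k$. By Lemmas \ref{tails}(a) and \ref{localize}, the node used either has type in $C^i$, or is a word $(t,a)$ with $t$ extending a member of $B^i$. The roots obtained for the words are pairwise incomparable. Indeed, suppose that the root for $i$ precedes the root for some $k>i$. By (4) it is an initial segment of some $\beta\in L^k$, which is a branch since the root has rank greater than $p$. This contradicts Lemma \ref{trim}.

Let $g_i$ be the resulting tail, suitably signed and restricted to $\rng v_i$, with its least rank deleted in the case of a word. Then $g_i$ is an $N$-high signed atom and $g_i(v_i)\ge1/4$. For $b=N^{-1}\sum g_i$ we have $\kappa_j(b)\le1/N$, as the intervals are disjoint, and $\tau(b)\le2/N+2^{-p}$ by Lemma \ref{tails}. So $|b|\le1$, $\nu(b)\le3/N$ and $b(v)\ge1/4$. Letting $N\to\infty$ and using \eqref{ris}, we obtain an active RIS in $Y$.
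\end{proof}

Lemmas \ref{branch} and \ref{split} and Theorems \ref{spc} and \ref{sat} prove Theorem \ref{A}.

\section{An $\ell_1$-saturated space}
We return to Section 2, with any permitted $\F_0$, and declare every scheme of mass at most $1$ to be $p$-admissible for all $p$. Let now $\theta=10^{-3}m_2^{-2}$.

An atom $(\eta,I)$ is \emph{$p$-remote} if $\eta$ has a protected type greater than $p$, or if $\eta$ has type $0$ and $p\le\rank\xi<\min I$ for some $\xi\preceq\eta$. For each $q$ there is one node of type $0$ and rank $q$ without predecessor, and its start and increment are zero. For each node $\xi$ of type $0$ and rank $p<q$, and each $p$-remote atom $g$ living in $(p,q)$, there are two nodes of type $0$ and rank $q$ with predecessor $\xi$ and increments $\pm\theta g$. Chains of type $0$ may thus be continued indefinitely. In this section $\X$ denotes the resulting space.

Let $H_p(x)$ be the supremum of $|g(x)|$ over $p$-remote atoms $g$. We add to the definition of a RIS the condition
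\begin{equation}\label{Hnull}
\lim_p\limsup_kH_p(x_k)=0.
\end{equation}
Let $\Omega$ be the set of nodes whose type is $0$ or protected. Their increments have mass at most $\theta$.

\begin{lemma}\label{transfer}
If $u$ vanishes on $\Omega$ and $x=i_qu$, then $H_p(x)\le8\|x\|/m_p$ for $p\ge1$. Lemmas \ref{basic}, \ref{exact}, \ref{james} and Proposition \ref{rigid} hold in the present space.
\end{lemma}
\begin{proof}
The value of an atom at $x$ is a difference of two numbers $(P_rx)(\eta)$, which we compute by \eqref{eval}. For protected types greater than $p$ this gives the bound $8\|x\|/m_p$. A $p$-remote atom of type $0$ vanishes at $x$ if its interval lies after $q$. Otherwise only increments with start at least $p$ occur, and we get the bound $2\theta H_p(x)$. The first assertion follows. In particular the sequence $(d_{\zeta_k})$ in the proof of Proposition \ref{rigid} is still a RIS.

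The only other change is that nodes of type $0$ need not satisfy condition (i) of Lemma \ref{basic}. We check (ii) instead. By induction on the rank, a $p$-remote atom $g$ has $\kappa_j(g)=0$ for $j\le p$, and $\kappa_j(g)\le1/m_p$ for all unprotected $j\ge1$. Let $\gamma$ have type $0$, and let $\xi\preceq\gamma$ be the first node of rank greater than $p$. On all but one of any successive vectors after $p$, $\gamma-b_\xi$ acts as the $p$-remote atom $g=(\gamma,(\rank\xi,\infty))$, and the same holds for $D_k$. In Lemma \ref{exact}, use \eqref{Hnull} to choose $p\ge j$ with $H_p(x_k)\le m_j^{-3}$ for large $k$, and use only such $k$ with $x_k>p$. In Proposition \ref{rigid}, take $p=q_0$ and use exactness, noting that the $j_n$ are unprotected.
\end{proof}

\begin{proposition}\label{lone}
The space $\X$ is $\ell_1$-saturated.
\end{proposition}
\begin{proof}
Let $Y$ be a block subspace, and suppose that all its bounded block sequences satisfy \eqref{Hnull}. Every normalized block sequence is now active, so Lemma \ref{james} gives a normalized RIS in $Y$. Lemma \ref{exact} then gives a bounded block sequence $(y_n)$ in $Y$ with $\inf y_n(\eta_n)>0$, for nodes $\eta_n$ of protected types tending to infinity. This violates \eqref{Hnull}.

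So $Y$ contains a bounded sequence $(x_k)$ with $\rng x_k\subset(q_{k-1},q_k)$ and $g_k(x_k)\ge\delta>0$, where $g_k$ is $q_{k-1}$-remote and lives in $(q_{k-1},q_k)$. Chains of type $0$ with ranks $q_0,q_1,\dots$ and increments $\pm\theta g_k$ show that $\|\sum\alpha_kx_k\|\ge\theta\delta\sum|\alpha_k|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
It remains to consider an operator $T$. Let $S=T-\lambda Id$, with $\lambda$ from Proposition \ref{rigid}. RIS are weakly null and all atoms are admissible, so $Sx_k\to0$ for every RIS. Suppose that $S$ is not compact, so that $a=\limsup_s\|(Id-P_s)S\|>0$. Replacing $S$ by $a^{-1}(Id-P_s)S$ for a large $s$, we may assume that $\|S\|\le2$ and $a=1$. Then for each $p$ there are a finitely supported $x>p$ with $\|x\|\le3$ and an atom $g$ with a finite interval after $p$ such that $g(Sx)>1/2$.

If the $u_k$ vanish on $\Omega$, the splitting in the proof of Lemma \ref{split} still produces RIS, by Lemma \ref{transfer}. So $S$ tends to zero on bounded block sequences $(i_{q_k}u_k)$ of this kind. Hence for each $\e>0$, all finitely supported $x$ far enough out satisfy
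\begin{equation}\label{upper}
\|Sx\|\le4\sup_{\gamma\in\Omega}|x(\gamma)|+\e\|x\|.
\end{equation}

\textbf{Step 1: a lower estimate.} Let $2\le n\le r_0<q_1<r_1<\dots<q_n<r_n$. Suppose that each $r_k$ is so large that $|d^*_\xi(Sx)|\le n^{-2}$ whenever $\rank\xi=r_k$, $\|x\|\le6$ and $\max\rng x\le q_k$. Let $\|x_k\|\le6$ and $\rng x_k\subset(r_{k-1},q_k]$, and let $g_k$ be atoms living in $(r_{k-1},r_k)$. For independent uniform signs $\epsilon_k$, consider the chain $\xi_1,\dots,\xi_n$ of type $2$ with ranks $r_k$ and increments $\epsilon_kg_k/m_2$. Since $\xi_k$ is independent of $\epsilon_l$ for $l>k$, \eqref{eval} gives
\begin{equation}\label{lower}
\mathbb E\Big(S\sum_k\epsilon_kx_k\Big)(\xi_n)\ge\frac1{m_2}\sum_kg_k(Sx_k)-1.
\end{equation}

\textbf{Step 2: random vectors with sparse supports.} Apply Step 1 beyond a given $p$, with $n=N$, $\|x_k\|\le3$ and $g_k(Sx_k)>1/2$. Put $q=r_N$, $g=(\xi_N,(r_0,q])$ and $v=N^{-1}\sum\epsilon_kx_k$. Then $\mathbb E|v(\gamma)|^2\le9/N$ for each $\gamma$. Obtain $u$ from $v|_{\Gamma_q}$ by deleting the values of modulus at most $N^{-1/4}$. Then $\|u\|\le3$ and $u$ vanishes on $\Gamma_p$. Since $g\circ S\circ i_q$ has norm at most $16$, for large $N$ we get
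\begin{equation}\label{random}
\mathbb E\,g(Si_qu)\ge\frac1{3m_2},\qquad\mathbb P(u(\gamma)\neq0)\le9N^{-1/2}\quad(\gamma\in\Gamma_q).
\end{equation}

\textbf{Step 3: conclusion.} Fix a large $M$. Take independent pairs $(u_k,g_k)$, $k\le M$, as in \eqref{random}, with the same $N$. Place them far out and successively, so that their numbers $q_k$ and suitable $r_k$ meet the requirements of Step 1 for $n=M$. Obtain $\tilde u_k$ from $u_k$ by deleting the nodes $\gamma$ with $u_l(\gamma|q_l)\ne0$ for some $l<k$. By independence this changes $\mathbb E\,g_k(Si_{q_k}u_k)$ by at most $3\cdot16\cdot9MN^{-1/2}$. For $N$ large we can therefore fix an outcome such that the vectors $x_k=i_{q_k}\tilde u_k$ satisfy $\sum_kg_k(Sx_k)\ge M/(4m_2)$. By \eqref{lower}, for some signs $x=\sum\epsilon_kx_k$ satisfies
\[
\|Sx\|\ge M/(4m_2^2)-1.
\]
For each node, the first sum in \eqref{sum} now has at most one nonzero term. So $|x(\gamma)|\le3+24\theta M$ on $\Omega$, by \eqref{eval} applied to each $x_k$. Now \eqref{upper} with $\e=1/(6M)$ gives $\|Sx\|\le13+96\theta M$. Since $96\theta<1/(4m_2^2)$, this is a contradiction for large $M$.
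\end{proof}

\end{document}
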